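\documentclass{amsart}

\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
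\newcommand{\tX}{\widetilde{X}}
\newcommand{\tU}{\widetilde{\mathcal{U}}}
\newcommand{\tS}{\widetilde{\Sigma}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\relint}{relint}

\title[Finite images of toric singularities]{Finite images of toric singularities:~a local Occhetta--Wi\'sniewski theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a normal complex germ which is the image of a toric germ under a finite map is the quotient of a toric germ by a finite group. No grading or equivariance is assumed, and the singularities need be neither isolated nor $\mathbb{Q}$-factorial. This extends the recent solution of Gurjar's conjecture from smooth germs to all toric germs. The main step is a smoothness criterion:~a finite image of a toric germ is smooth if it is factorial and has no quasi-\'etale cover. The proof uses families of holomorphic discs and an averaging process on plurisubharmonic functions to construct a torus action on the target.
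\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A normal complex germ which is finitely covered by a smooth germ is a quotient singularity \cite{FC,LS}. Two difficulties arise when one asks for the analogous statement about covers by toric germs. First, a non-simplicial toric germ has no finite smooth cover, since it is not $\QQ$-factorial. Second, an arbitrary finite map of germs has no relation to the torus action. The target therefore comes with no grading, and there is no projective variety on which to look for rational curves. In this paper we resolve both difficulties and determine all normal finite images of toric germs.

\subsection{Overview}

Lazarsfeld \cite{Laz}, answering a question of Remmert and Van de Ven, proved that a smooth image of projective space is a projective space. Occhetta and Wi\'sniewski \cite{OW} reached the same conclusion for smooth projective images of complete toric varieties, provided the image has Picard number one. They conjectured that without this proviso the image is toric. Achinger, Witaszek and Zdanowicz \cite{AWZ1,AWZ2} related this conjecture to liftings of Frobenius and proved it for surfaces and Fano threefolds. See \cite{KT,Tot,Sar} for further results.

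The local counterpart of Lazarsfeld's theorem is Gurjar's conjecture, which predicts that normal finite images of smooth varieties have quotient singularities; see \cite[Conjecture 1.1]{FC}. It was proved very recently in \cite{FC} and \cite{LS}. This covers images of simplicial toric germs, and we claim nothing new in that case. Our subject is the local counterpart of the Occhetta--Wi\'sniewski problem:
\begin{center}
\emph{Which normal germs are finite images of toric germs?}
\end{center}
We know of no earlier answer even when the source is the threefold node. Theorem \ref{thm:main} says that the images are exactly the finite quotients of toric germs.

Standard covering constructions reduce the problem to showing that an image $Y$ is smooth if it is factorial and has no quasi-\'etale cover. We argue by contradiction, in four steps.

We first study families of discs in $Y$ whose general member avoids the singular locus. If $Y$ is singular, they single out a small toric modification of each sheet of the cover, and these modifications match up. Next, we repeatedly translate a plurisubharmonic function by the torus and average it over the sheets. The exceptional loci prevent its Lelong numbers from tending to zero, and this forces the existence of a valuation of $Y$ all of whose extensions are monomial. Third, we show that after replacing the cover by a degeneration, every such valuation comes from a torus action on $Y$. Finally, this action yields a foliation which is toric on every sheet, and hence a divisor on $Y$ which cannot be Cartier.

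Several ingredients have a history. Using that a lifted curve meets the toric divisors to gain positivity is the idea of \cite{OW}, following \cite{Laz}. Finite-dimensional models for families of arcs appear in \cite{Dr,KN}. Playing a multivalued foliation against the branch divisor is a method of Hwang and Mok \cite{HwM}. The reduction to the factorial case is an instance of the iteration of Cox rings \cite{BM}. We do not use the results of \cite{FC,LS}.

\subsection{Definitions:~the defect and charts}

All germs are complex analytic. A \emph{quasi-\'etale cover} is a finite surjection of normal germs which is unramified in codimension one.

\begin{notation}\label{not:main}
Let $N$ be a lattice of rank $n\geq2$ with dual $M$. For a strongly convex rational cone $\tau\subset N_\RR$, let $U_\tau$ be the affine toric variety and $O_\tau$ its closed orbit. Fix such a cone $\sigma$ of dimension $n$, with primitive ray generators $v_i$, and let $X$ be the germ of $U_\sigma$ at its fixed point. Every germ of a toric variety has this form, and we call it a \emph{toric germ}. We write $D_i$ for the divisor of $v_i$, $\Theta$ for an invariant volume form, and $\partial_u$ for the derivation $\chi^m\mapsto\langle m,u\rangle\chi^m$. Each $u\in\sigma$ defines a \emph{monomial valuation}
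\[
u\Bigl(\sum c_m\chi^m\Bigr)=\min\{\langle m,u\rangle : c_m\neq0\}.
\]

Let $f\colon X\to Y$ be a finite surjection onto a normal germ. Let $p\colon\tX\to X$ be the Galois closure of $f$, let $\Gamma$ be the Galois group of $\tX\to Y$, and put $d=|\Gamma|$. For $\gamma\in\Gamma$ and a meromorphic function $g$ on $X$, set
\[
p_\gamma=p\circ\gamma,\qquad g_\gamma=g\circ p_\gamma,\qquad \Nm g=\prod_{\gamma\in\Gamma}g_\gamma .
\]
\end{notation}

\begin{notation}\label{not:fact}
In addition to Notation \ref{not:main}, assume that $Y$ is factorial and has no nontrivial quasi-\'etale cover. Let $\omega$ generate the canonical sheaf of $Y$, and define $J\in\cO_X$ and $b\in\cO_Y$ by
\[
f^*\omega=J\Theta,\qquad b=\Nm J.
\]
\end{notation}

\begin{definition}
The \emph{defect} of $f$ is the rational piecewise linear function
\[
a\colon\sigma\to\RR,\qquad a(u)=u(J)-\tfrac1d\,u(b).
\]
The \emph{space of symmetries} of $f$ is $\ft_f=\{u\in N_\QQ:\partial_u\cO_Y\subset\cO_Y\}$.
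\end{definition}

The next definition describes what we extract from families of discs. For $\tau\subset\sigma$, the \emph{normalization of $U_\tau$ along $p_\gamma$} is the normalization of the main component of $U_\tau\times_{U_\sigma,p_\gamma}\tX$.

\begin{definition}\label{def:chart}
A \emph{chart} for $f$ consists of a morphism of normal germs $Z\to\tX$ and, for each $\gamma\in\Gamma$, a cone $\tau_\gamma$ spanned by some of the $v_i$, subject to two conditions.
\begin{enumerate}[label=(\alph*)]
\item\label{chart:a} For every $\gamma$, the germ $Z$ is isomorphic over $\tX$ to a germ of the normalization of $U_{\tau_\gamma}$ along $p_\gamma$, at a point above $O_{\tau_\gamma}$. We write $q_\gamma\colon Z\to U_{\tau_\gamma}$ for the resulting finite map.
\item\label{chart:b} Suppose that a prime divisor $B'\subset Z$ dominates a prime divisor $B\subset\tX$, and that $\iota\in\Gamma$ fixes $B$ pointwise. Then $\tau_{\gamma\iota}=\tau_\gamma$ for all $\gamma$, and $\iota$ lifts to an automorphism of $Z$ fixing $B'$ pointwise.
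\end{enumerate}
The chart is \emph{trivial} if $Z\to\tX$ is finite. Otherwise, let $S$ be an irreducible component of the locus where $Z\to\tX$ is not quasi-finite. Each $q_\gamma(S)$ is then the closure of an orbit $O_{\rho_\gamma}$; see Lemma \ref{l:cones}. We call $S$ an \emph{exceptional component} and the $\rho_\gamma$ its \emph{cones}.
\end{definition}

\begin{example}
Charts make sense under Notation \ref{not:main} alone. Let $f$ be the identity of the node $xy=zw$, so that $\sigma$ is the cone over a square. If $\tau$ is the cone over a diagonal, then $U_\tau$ is an open subset of a small resolution. Its germ at a point of the exceptional curve is a nontrivial chart.
\end{example}

\subsection{Statement of results}

\begin{theorem}\label{thm:main}
Let $f\colon X\to Y$ be a finite surjection from a toric germ onto a normal germ. Then $Y\simeq Y^+/G$, where $Y^+$ is a toric germ and $G$ is a finite group acting freely in codimension one.
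\end{theorem}

The germs $Y^+/G$ are known as \emph{toric quotient singularities}; see for instance \cite{Mor}. We deduce Theorem \ref{thm:main} from the following special case.

\begin{theorem}[Smoothness criterion]\label{thm:smooth}
Under Notation \ref{not:fact}, the germ $Y$ is smooth.
\end{theorem}

The first three steps of its proof are the three parts of our next result.

\begin{theorem}\label{thm:steps}
Under Notation \ref{not:fact}, the following hold.
\begin{enumerate}
\item\label{step:chart} If $Y$ is singular, then $f$ has a nontrivial chart.
\item\label{step:zero} If $\rho_\gamma$ are the cones of an exceptional component of a chart, then $a$ vanishes at a rational point of $\relint\rho_\gamma$ for some $\gamma$.
\item\label{step:sym} If $\dim\ft_f$ is maximal among all finite surjections from toric germs onto $Y$, then every rational zero of $a$ lies in $\ft_f$.
\end{enumerate}
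\end{theorem}

\subsection{Consequences}

Applying Theorem \ref{thm:main} at each point gives a descent statement.

\begin{corollary}
Let $X\to Y$ be a finite surjective morphism of normal complex varieties or analytic spaces. If $X$ has toric quotient singularities, for example if $X$ is toroidal, then so does $Y$.
\end{corollary}

\begin{example}
An isolated complete intersection singularity of dimension at least four is factorial \cite[XI]{SGA2} and has simply connected link \cite{Hamm}. By Theorem \ref{thm:smooth}, it is never a finite image of a toric germ.
\end{example}

\begin{remark}
The projective problem of Occhetta and Wi\'sniewski concerns the special case in which $f$ is a homogeneous map of affine cones. Even when $Y$ is a cone, Theorem \ref{thm:main} says more, because a finite map from a toric germ to $Y$ need not have a finite homogeneous leading term.
\end{remark}

\section{Conjugates of monomial valuations:~preliminaries}

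We assume Notation \ref{not:fact} from here through Section \ref{sec:smooth}. The divisor of $J$ is the sum of $\sum D_i$ and the ramification divisor of $f$. Hence all exponents of $J$ are interior to $\sigma^\vee$, and $u(J)>0$ for $u\neq0$. Moreover, $\{b=0\}\subset\tX$ contains every divisor which is ramified over $Y$ or which some $p_\gamma$ maps to the toric boundary.

An \emph{inertia element} is an $\iota\in\Gamma\smallsetminus\{1\}$ fixing a prime divisor of $\tX$ pointwise. The quotient of $\tX$ by the group they generate is quasi-\'etale over $Y$, so they generate $\Gamma$.

Let $u\in\sigma$ be rational and nonzero, and let $w$ be a valuation on $\tX$ extending $u$ along $p$. Then $w=c\cdot\ord_E$ for some $c>0$ and some prime divisor $E$ on the normalization of a toric modification. The valuations
\[
w_\gamma(g)=w(g_\gamma)\qquad(\gamma\in\Gamma)
\]
are all the extensions of $u|_{\cO_Y}$ to $\cO_X$. We call them the \emph{conjugates} of $u$. Define $u^\gamma\in\sigma\cap N_\QQ$ by $\langle m,u^\gamma\rangle=w_\gamma(\chi^m)$, so that $w_\gamma(g)\geq u^\gamma(g)$ for $g\in\cO_X$. The multiset of the $u^\gamma$ does not depend on $w$. We set $0^\gamma=0$.

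\begin{lemma}\label{l:defect}
We have $a\geq0$. For rational $u\neq0$,
\begin{equation}\label{eq:drop}
\frac1d\sum_\gamma u^\gamma(J)\leq u(J)-a(u).
\end{equation}
If moreover $a(u)=0$, then for all $\gamma$ we have $w_\gamma=u^\gamma$, $u^\gamma(J)=u(J)$ and $a(u^\gamma)=0$.
\end{lemma}

\begin{proof}
For a meromorphic $n$-form $\eta$, put $w(\eta)=c(1+\ord_E\eta)$. Since $p_\gamma^*\Theta$ is a product of logarithmic differentials, $w(p_\gamma^*\Theta)\geq0$, with equality for $\gamma=1$. Therefore
\[
u(J)=w(\omega)=w_\gamma(J)+w(p_\gamma^*\Theta).
\]
As $\sum_\gamma w_\gamma(J)=u(b)$, we get \eqref{eq:drop} and $a(u)=\frac1d\sum_\gamma w(p_\gamma^*\Theta)\geq0$. By continuity $a\geq0$ on $\sigma$.

If $a(u)=0$, then each $p_\gamma^*\Theta$ has a pole along $E$. Hence $u^\gamma\neq0$. The residue is a constant multiple of $\bigwedge d\log\chi^{m}_\gamma|_E$, where $m$ runs through a basis of $(u^\gamma)^\perp\cap M$. So $E$ dominates the toric divisor defined by $u^\gamma$, which means that $w_\gamma=u^\gamma$. The displayed equation gives $u^\gamma(J)=u(J)$, and $u^\gamma(b)=u(b)$ since $b\in\cO_Y$.
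\end{proof}

\begin{lemma}\label{l:inertia}
Suppose $\iota\in\Gamma$ fixes a prime divisor $B$ pointwise. Let $\xi$ be a meromorphic vector field on $\tX$ which is holomorphic and tangent to $B$ at a general point of $B$. Then for every meromorphic $g\neq0$, the function $\xi(\log(g\circ\iota))-\xi(\log g)$ vanishes on $B$.
\end{lemma}

\begin{proof}
At a general point of $B$, the map $\iota$ is a reflection. So $(g\circ\iota)/g$ is a unit there, and its restriction to $B$ is a root of unity.
\end{proof}

\begin{lemma}\label{l:homog}
Let $u\in\sigma$ be rational and nonzero. If $\partial_ub\in\CC b$, then $u^\gamma=u$ for all $\gamma$.
\end{lemma}

\begin{proof}
Let $\xi$ be the lift of $\partial_u$ along $p$. As $\partial_u$ is tangent to the components of $\{b=0\}$, the field $\xi$ is holomorphic in codimension one and tangent to the components of $\{b=0\}\subset\tX$. Fix $m\in M$. The divisor of $\chi^m_\gamma$ is supported in $\{b=0\}$, so $h_\gamma=\xi(\log\chi^m_\gamma)$ is holomorphic on $\tX$. By Lemma \ref{l:inertia}, $h_{\gamma\iota}(0)=h_\gamma(0)$ for every inertia element $\iota$. Hence $h_\gamma(0)=h_1(0)=\langle m,u\rangle$.

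On the other hand, at a general point of $E$ there are coordinates in which $E=\{x=0\}$ and $\xi=cx\,\partial/\partial x$. So $h_\gamma$ has the constant value $w(\chi^m_\gamma)$ on $E$, and $h_\gamma(0)=\langle m,u^\gamma\rangle$.
\end{proof}

The space $\ft_f$ generates a compact torus which acts compatibly on $X$ and $Y$. From now on we choose $\omega$ to be an eigenvector of this torus, which does not change $a$. For $\lambda\in\ft_f$, the derivation $\partial_\lambda|_{\cO_Y}$ extends uniquely to $\tX$, and the extension is the lift of $\partial_\lambda$ along every $p_\gamma$. Thus
\begin{equation}\label{eq:eigen}
\partial_\lambda b\in\CC b\quad\text{and}\quad\partial_\lambda\Nm\chi^m=d\langle m,\lambda\rangle\Nm\chi^m\qquad(\lambda\in\ft_f,\ m\in M).
\end{equation}

For a cone $\rho\subset\sigma$, let $\bar\rho$ denote the smallest face of $\sigma$ containing it.

\begin{lemma}\label{l:cones}
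Let $S$ be an exceptional component of a chart, of codimension $c$.
\begin{enumerate}
\item\label{cones:1} Each $q_\gamma(S)$ is the germ of the closure of $O_{\rho_\gamma}$ for a face $\rho_\gamma$ of $\tau_\gamma$. We have $\dim\rho_\gamma=c<\dim\bar\rho_\gamma$, while $\dim\rho=\dim\bar\rho$ for every proper face $\rho$ of $\rho_\gamma$.
\item\label{cones:2} If $u\in\rho_\gamma$ is rational, then every $u^\delta$ lies in $\bigcup_\epsilon\rho_\epsilon$. If $u\in\relint\rho_\gamma$, then every $\relint\rho_\epsilon$ contains some $u^\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $U_{\tau_\gamma}\to U_\sigma$ sends $O_\rho$ onto $O_{\bar\rho}$. It fails to be quasi-finite exactly on the closures of the orbits with $\dim\rho<\dim\bar\rho$. The corresponding locus of $Z\to\tX$ is the preimage of this set under the finite open map $q_\gamma$. Going down gives \eqref{cones:1}.

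For \eqref{cones:2}, assume $u\neq0$. The center of $u$ on $U_{\tau_\gamma}$ contains $q_\gamma(S)$. By going down, $u$ extends along $q_\gamma$ to a valuation $w$ on $Z$ whose center contains $S$. The $u^\delta$ are, up to order, the functionals $m\mapsto w(\chi^m_\epsilon)$. For $m\in\rho_\epsilon^\vee\cap M$, the function $\chi^m_\epsilon$ is regular at a general point of $S$, so $w(\chi^m_\epsilon)\geq0$. If $u\in\relint\rho_\gamma$, then the center is $S$, and the inequality is strict unless $m\in\rho_\epsilon^\perp$.
\end{proof}

\section{Families of discs:~proof of Theorem \ref{thm:steps}(\ref{step:chart})}

In this section we construct a chart, and show that $Y$ is smooth if it is trivial. Write $y$ for the base point of $Y$. Fix a finite map $\pi\colon Y\to(\CC^n,0)$ and write $\pi^*(dz_1\wedge\dots\wedge dz_n)=j\omega$. Fix a nonzero $\beta\in\cO_Y$ which vanishes on $\Sing Y$ and on $\{jb=0\}$.

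\subsection{The parameter space}

A \emph{wedge} is a germ $(\CC^2,0)\to Y$, written $(s,t)\mapsto\varphi_s(t)$, such that $\beta\circ\varphi_0\not\equiv0$ and no point other than the origin maps to $\Sing Y$. Wedges exist. Indeed, preimages of subsets of codimension at least two under the Cox presentation $\CC^l\to U_\sigma$ \cite{Cox} have codimension at least two, so a general plane in $\CC^l$ gives a wedge.

Choose a wedge for which $\ord_t(\beta\circ\varphi_0)$ is minimal, and put $r=\ord_t(j\circ\varphi_0)$. Choose a disc $\Delta$ about $0$ so small that $\beta\circ\varphi_0$ has no other zero on $\overline\Delta$. Let $P$ be a small neighborhood of $0$ in the vector space of pairs $\alpha=(s,g)$, where $s\in\CC$ and $g\in\CC[t]^n$ has degree at most $r$. Put
\[
\delta_\alpha=\pi\circ\varphi_s+g.
\]
For a tangent vector $\dot\alpha$ to $P$, we write $\dot\delta\in\cO_\Delta^n$ for the corresponding derivative of $\delta_\alpha$.

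Near $\partial\Delta$, the map $\delta_\alpha$ has a unique lift to $Y$ close to $\varphi_0$. Let $P'\subset P$ be the set of $\alpha$ for which this lift extends to a disc $\varphi_\alpha\colon\overline\Delta\to Y$. It is analytic, since it is defined by the vanishing of the negative Laurent coefficients in an embedding of $Y$. Call $\alpha\in P'$ \emph{good} if $\varphi_\alpha$ avoids $\Sing Y$. In that case $d\pi$ identifies $\varphi_\alpha^*T_Y$ with a subsheaf $\cE_\alpha\subset\cO_\Delta^n$ of colength $r$, containing $(j\circ\varphi_\alpha)\cO_\Delta^n$.

\begin{lemma}\label{l:unobs}
\leavevmode
\begin{enumerate}
\item\label{unobs:1} At a good point $\alpha$, the set $P'$ is a submanifold of codimension $r$ with tangent space $\{\dot\alpha:\dot\delta\in\cE_\alpha\}$, and evaluation at any $t\in\Delta$ is a submersion $P'\to Y$.
\item\label{unobs:2} Let $H'\to(P',\alpha)$ be a map from a smooth germ. Suppose that $\varphi_\alpha$ meets only smooth points and quotient singularities, and that the preimage of $\Sing Y$ in $H'\times\Delta$ has codimension at least two. Then $H'$ maps into a submanifold of $P$ of codimension $r$.
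\end{enumerate}
\end{lemma}

\begin{proof}
We treat both parts at once. At each of the finitely many $t$ with $\varphi_\alpha(t)\in\Sing Y$, take a smooth quasi-\'etale cover of $(Y,\varphi_\alpha(t))$. By purity, the evaluation map of $H'$ lifts to it. Gluing these covers to the smooth locus of $Y$ along the graph of $\varphi_\alpha$, we obtain a manifold which submerses onto a neighborhood of $\overline\Delta$ and in which our discs are sections. By Royden's lemma \cite{Roy}, a neighborhood of the central section is the product of a disc and a ball.

So the nearby sections form an open subset of $A^n$, where $A$ is the disc algebra of $\Delta$. Composition with $\pi$ maps this subset holomorphically to $A^n$. The derivative at the central section is a matrix whose determinant is a unit times $j\circ\varphi_\alpha$. Thus the map is an embedding onto a submanifold of codimension $r$. Since $j\circ\varphi_\alpha$ has $r$ zeros, polynomials of degree less than $r$ surject onto the normal space, so $P\to A^n$ is transverse to this submanifold. This proves \eqref{unobs:2} and the first half of \eqref{unobs:1}.

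Finally, fix $t_0\in\Delta$. Every section of $\cE_\alpha$ is congruent to a polynomial of degree at most $r$ modulo $(t-t_0)(j\circ\varphi_\alpha)\cO^n_\Delta\subset(t-t_0)\cE_\alpha$. So evaluation at $t_0$ is a submersion.
\end{proof}

Let $H$ be a small connected representative of the normalization of an irreducible component of $(P',0)$ containing the $s$-axis. Its general point is good, so $h:=\dim H=\dim P-r$. Let $\ev\colon\cU=H\times\Delta\to Y$ be the evaluation map. Every component of $\{\beta\circ\ev=0\}$ is finite and surjective over $H$. By Lemma \ref{l:unobs},
\begin{equation}\label{eq:subm}
\text{$\ev$ is a submersion at the general point of every such component.}
\end{equation}

Put $H_0=\{\alpha\in H:\varphi_\alpha(0)=y\}$. Let $H^\circ\subset H$ be the dense Zariski open set of good points over which the reduced space $\{\beta\circ\ev=0\}$ is \'etale. A \emph{test arc} at $\alpha\in H_0$ is a germ $(\CC,0)\to(H,\alpha)$ which maps nonzero points into $H^\circ$. It determines a wedge. By our minimal choice, it follows that
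\begin{equation}\label{eq:onezero}
\text{for every $\alpha\in H_0$, the function $\beta\circ\varphi_\alpha$ vanishes only at $t=0$.}
\end{equation}

Given a test arc, consider the smooth surface $\Sigma=(\CC,0)\times\Delta$. Away from the origin, $d\pi$ embeds the pullback of $T_Y$ in $\cO_\Sigma^n$. This subsheaf extends to a reflexive, hence locally free, subsheaf $\cE\subset\cO_\Sigma^n$ whose determinant is generated by the pullback of $j$. Its restriction $\cE_0\subset\cO_\Delta^n$ to the central disc has colength $r$ and contains $t^r\cO^n_\Delta$. The quotient $\cO^n_\Sigma/\cE$ is finite and flat over $(\CC,0)$, and $\dot\alpha\mapsto\dot\delta$ is surjective modulo $t^{r+1}$. Hence the tangent spaces of $H$ converge along the test arc to $\{\dot\alpha:\dot\delta\in\cE_0\}$, and
\begin{equation}\label{eq:count}
\dim\{\dot\alpha:\dot\delta\in t\cE_0\}=h-n.
\end{equation}

\subsection{Lifting the discs}

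Let $\tU$ be the normalization of a component of $\cU\times_Y\tX$ dominating $\cU$. It is a finite Galois cover of $\cU$. Let $e_\gamma\colon\tU\to X$ be the map induced by $p_\gamma$. For a test arc, let $\tS$ be the normalization of $\Sigma\times_\cU\tU$.

\begin{lemma}\label{l:onepoint}
The surface $\tS$ has a single point above the origin. In particular, $\tU$ has a single point above $(\alpha,0)$ for each $\alpha\in H_0$.
\end{lemma}

\begin{proof}
The complement of $\{\beta\circ\ev=0\}$ in $H^\circ\times\Delta$ is a fiber bundle over $H^\circ$, and $\tU$ restricts to a connected covering of it. For $t_0$ near $\partial\Delta$, the section $t=t_0$ is mapped into a small ball in $\{\beta\neq0\}$, so the covering is trivial along this section. Thus the covering is connected over every fiber.

Along a test arc, all branch points tend to $t=0$ by \eqref{eq:onezero}. So for any smaller disc $\Delta'\ni0$, the covering is connected over $\{s\}\times\Delta'$ for all small $s\neq0$. The lemma follows.
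\end{proof}

By \eqref{eq:subm}, a prime divisor of $\tU$ which $e_\gamma$ maps into the toric boundary dominates some $D_i$. Let $\tau_\gamma$ be the cone spanned by those $v_i$ for which this happens. For $m\in\tau_\gamma^\vee\cap M$, the function $\chi^m\circ e_\gamma$ has no poles. So $e_\gamma$ lifts to $U_{\tau_\gamma}$, and from now on we regard it as a map
\[
e_\gamma\colon\tU\to U_{\tau_\gamma}.
\]
The divisors just considered surject onto $H$. By \eqref{eq:onezero} and Lemma \ref{l:onepoint}, they contain every point above $H_0\times\{0\}$. Hence $e_\gamma$ maps these points to $O_{\tau_\gamma}$.

The following is the key estimate of this section.

\begin{proposition}\label{p:vanish}
Let $F\subset H_0$ be an irreducible analytic subset such that some $e_\gamma$ is constant above $F\times\{0\}$. Then for a general $\alpha\in F$, every test arc at $\alpha$, and every $\dot\alpha\in T_\alpha F$, we have $\dot\delta\in t\cE_0$. In particular, $\dim F\leq h-n$.
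\end{proposition}

\begin{proof}
For $u\in N_\CC$, let $\theta(u)\in\cO_{\tS}^n$ be the pullback of $\partial_u(\pi\circ f)$ by $e_\gamma$. Near a point above a smooth point of $Y$, with coordinates $y_1,\dots,y_n$, it is the image under $d\pi$ of the holomorphic vector $(\partial_uy_1,\dots,\partial_uy_n)$. So $\theta(u)$ is a section of $\cE\otimes\cO_{\tS}$ away from the origin, and hence everywhere by normality.

If $v_i\in\tau_\gamma$, then by Lemma \ref{l:onepoint} there is a curve through the origin of $\tS$ which maps into $D_i$. The section $\theta(v_i)$ of $\cE\otimes\cO_{\tS}$ vanishes on it, because $\partial_{v_i}$ takes values in the ideal of $D_i$. Therefore
\begin{equation}\label{eq:theta}
\text{for $u\in\CC\tau_\gamma$, the section $\theta(u)$ of $\cE\otimes\cO_{\tS}$ vanishes at the origin.}
\end{equation}

Take $\alpha$ at which $F$ is smooth and immersed in $P$, and take a curve $z\mapsto\alpha(z)$ in $F$ with velocity $\dot\alpha$. By \eqref{eq:onezero}, the map $(z,t)\mapsto(\alpha(z),t^k)$ lifts to $\tU$ for some $k$. On this lift, each $\chi^m\circ e_\gamma$ is a power of $t$ times a unit. So there is a holomorphic $N_\CC$-valued function $\nu(t)$ with
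\[
\langle m,\nu(t)\rangle=\frac{\partial}{\partial z}\Big|_{z=0}\log(\chi^m\circ e_\gamma).
\]
For $m\in\tau_\gamma^\perp$, the function $\chi^m\circ e_\gamma$ is a nonzero constant on $t=0$. Hence $\nu(0)\in\CC\tau_\gamma$.

The arc $z=0$ lifts to $\tS$, and along it the chain rule gives $\dot\delta(t^k)=\theta(\nu(t))$. By \eqref{eq:theta}, the coordinates of $\dot\delta$ in a basis of $\cE_0$ have positive order. The dimension bound follows from \eqref{eq:count}.
\end{proof}

\subsection{The chart}

Let $Z^\sharp$ be the normalization of the closure of the graph of $(p_\gamma)_\gamma\colon\tX\dashrightarrow\prod_\gamma U_{\tau_\gamma}$. The $e_\gamma$ define a map $Q\colon\tU\to Z^\sharp$. Let $Z$ be the germ of $Z^\sharp$ at the image of the base point, and let $q_\gamma$ be the projections.

\begin{proposition}\label{p:chart}
These data form a chart, and $Q$ is equidimensional at the base point.
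\end{proposition}

\begin{proof}
The divisor $\{t=0\}\subset\tU$ has pure dimension $h$. By Proposition \ref{p:vanish}, it meets the central fiber of $e_\gamma=q_\gamma\circ Q$ in dimension at most $h-n$. So $Q$ and $Q|_{t=0}$ are equidimensional and open onto the normal germ $Z$. If the central fiber of $q_\gamma$ had positive dimension, its preimage in $\{t=0\}$ would have dimension greater than $h-n$. Thus $q_\gamma$ is finite. The induced map from $Z$ to the normalization of $U_{\tau_\gamma}$ along $p_\gamma$ is then finite and generically injective, hence an isomorphism of germs. This is condition \ref{chart:a}.

Let $B'$, $B$ and $\iota\neq1$ be as in \ref{chart:b}, and let $B''\subset\tU$ be a prime divisor dominating $B'$. By \eqref{eq:subm}, the space $\cU\times_Y\tX$ is smooth at the general point of the image of $B''$. Since $\iota$ fixes this image pointwise, it preserves the component $\tU$ and fixes $B''$ pointwise. Then $e_{\gamma\iota}=e_\gamma\circ\iota$, so $\tau_{\gamma\iota}=\tau_\gamma$. Hence $\iota$ acts on $Z^\sharp$ with $Q$ equivariant, and it fixes $B'$ pointwise.
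\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:steps}(\ref{step:chart})]
We assume that the chart above is trivial and prove that $Y$ is smooth. After shrinking $H$, the map $\ev$ is equidimensional, $H_0$ has pure dimension $h-n$, and the $e_\gamma$ are constant above $H_0\times\{0\}$. Let $\alpha$ be a general point of $H_0$. By Proposition \ref{p:vanish} and \eqref{eq:count},
\[
T_\alpha H_0=\{\dot\alpha:\dot\delta\in t\cE_0\}
\]
for every test arc at $\alpha$. Since $t\cE_0\supset t^{r+1}\cO_\Delta^n$, this equality determines $\cE_0$. So $\cE_0$ is independent of the test arc. By curve selection on the Nash blow-up, the tangent spaces of $H$ have a unique limit at $\alpha$, namely $\cT=\{\dot\alpha:\dot\delta\in\cE_0\}$.

Choose a linear projection $P\to\cT$. The tangent cone of an analytic germ is contained in the union of the limits of its tangent spaces \cite{Wh}, so the induced map $(H,\alpha)\to\cT$ is finite. We claim that it is unramified in codimension one.

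The germ $Y$ has rational singularities and $K_Y$ is Cartier, so $Y$ is klt \cite[5.13, 5.24]{KM}. A klt space has quotient singularities outside an analytic subset of codimension at least three \cite[\S5]{GK}. As $\ev$ is equidimensional, the discs meeting this subset form a set of codimension at least two in $H$. So Lemma \ref{l:unobs}(\ref{unobs:2}) applies at the general point of every divisor of $H$. There $H$ maps finitely and generically injectively to a manifold of dimension $h$, so $H\to P$ is an embedding. Its tangent space is close to $\cT$, which proves the claim. By purity of the branch locus, $H$ is smooth at $\alpha$, with tangent space $\cT$.

Let $W\subset H$ be a smooth germ of dimension $n$ transverse to $H_0$ at $\alpha$. Evaluation at $t=0$ is a finite map $W\to Y$. By Hartogs' theorem, $\ev^*\omega$ is holomorphic near $(\alpha,0)$. So its restriction to $W\times\{t\}$ is $g\,dx_1\wedge\dots\wedge dx_n$, where $x_1,\dots,x_n$ are coordinates on $W$ and $g$ is holomorphic in $(x,t)$. We have
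\[
\det(\partial\delta/\partial x_1,\dots,\partial\delta/\partial x_n)=(j\circ\ev)\,g.
\]
At $\alpha$, the columns form a basis of $\cE_0$, so the left side has order $r$ in $t$. So does $j\circ\varphi_\alpha$. Hence $g(\alpha,0)\neq0$, and $W\to Y$ is quasi-\'etale. By Notation \ref{not:fact}, it is an isomorphism.
\end{proof}

\section{Averaging over the sheets:~proof of Theorem \ref{thm:steps}(\ref{step:zero})}

Throughout this section, $S$ is an exceptional component with cones $\rho_\gamma$. We build a sequence of plurisubharmonic (psh) functions on $X$ whose Lelong numbers cannot tend to zero. We also show that they would tend to zero if the theorem failed.

For an ideal $\fa$, write $\log|\fa|=\max_i\log|g_i|$, where the $g_i$ are generators. If $\psi=\kappa\log|\fa|+O(1)$, put $u(\psi)=\kappa\,u(\fa)$.

By Lemma \ref{l:cones}(\ref{cones:1}), there are $m\in\rho_1^\perp\cap M$ and $e\in N\cap\RR\bar\rho_1$ with $\langle m,e\rangle\neq0$. Set
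\[
\phi=\tfrac12\log(1+|\chi^m|^2).
\]
This is a continuous function on $U_{\rho_1}$.

\begin{lemma}\label{l:psi0}
There is a psh function $\psi_0=\log|\fa_0|+O(1)$ on $U_\sigma$ such that
\begin{enumerate}
\item $\psi_0-\phi$ is psh on a neighborhood of $O_{\rho_1}$ in $U_{\rho_1}$, and
\item $u(\psi_0)=0$ whenever $u$ lies in a proper face of some $\rho_\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fp$ be the ideal of the closure of $O_{\bar\rho_1}$ in $U_\sigma$. Let $\fb$ be generated by the $\chi^{m'}$ such that both $m'$ and $m'+m$ lie in $\sigma^\vee$. Using monomial generators, $\log|\fb|+\phi$ is a maximum of functions $\frac12\log(|\chi^{m'}|^2+|\chi^{m'+m}|^2)$, so it is psh on $U_\sigma$.

If $\rho$ is a proper face of $\rho_1$, then $\rho$ and $\bar\rho$ have the same span. So $m\in\bar\rho^\perp$, and $\fb$ does not vanish on $O_{\bar\rho}$. Thus the zeros of $\fb$ on $U_{\rho_1}$ lie in $O_{\rho_1}$, and $\fp^l\subset\fb\fp$ on $U_{\rho_1}$ for some $l$. Put
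\[
\psi_0=\max\{\log|\fb|+\phi,\ l\log|\fp|\}.
\]
Near $O_{\rho_1}$, we have $\psi_0-\phi=\log|\fb|$, which is psh.

Finally, a proper face of $\rho_\gamma$ lies in a face of $\sigma$ of dimension less than $\dim\bar\rho_1$. So $0\leq u(\psi_0)\leq l\,u(\fp)=0$ on it.
\end{proof}

Let $T_c$ be the compact torus of $U_\sigma$. Given $t_0,t_1,\ldots\in T_c$, define
\[
\psi_{k+1}=\frac1d\sum_{\gamma\in\Gamma}\psi_k\circ t_k\circ p_\gamma .
\]
This function on $\tX$ is $\Gamma$-invariant, so it is a psh function on $Y$, and we pull it back to $X$. We take the $t_k$ to converge to $1$ so fast that all $\psi_k$ are defined on a fixed neighborhood $X_0=\{|\chi^{m_i}|<\epsilon_0\}$, where the $m_i$ generate $\sigma^\vee\cap M$. We have $\psi_k=d^{-k}\log|\fa_k|+O(1)$, where $\fa_{k+1}$ is generated by the norms of the elements of $t_k^*\fa_k$.

We also take each $t_k$ very general, for the following reason. The $T_c$-translates of $g\in\cO_X$ generate the ideal of the monomials occurring in $g$. So for a conjugate $w_\gamma$ of a rational $u$, we have $w_\gamma(t^*g)=u^\gamma(g)$ for all $t$ outside a proper real analytic subset of $T_c$. As there are only countably many $u$, we can arrange that
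\begin{equation}\label{eq:recursion}
u(\psi_{k+1})=\frac1d\sum_\gamma u^\gamma(\psi_k)\qquad\text{for all $k$ and all rational }u\in\sigma.
\end{equation}

\begin{lemma}\label{l:decay}
If $a>0$ on every $\relint\rho_\gamma$, then $u(\psi_k)\to0$ for every rational $u\in\rho_1$.
\end{lemma}

\begin{proof}
Let $R$ be the set of rational points of $\bigcup_\gamma\rho_\gamma$. By Lemma \ref{l:cones}(\ref{cones:2}), the formula $(\Psi g)(u)=\frac1d\sum_\gamma g(u^\gamma)$ defines a positive operator on functions on $R$. Put $\nu(u)=u(\psi_0)$ and $A(u)=u(J)$.

On each $\rho_\gamma$, the functions $\nu$ and $a$ are nonnegative and piecewise linear, and $\nu$ vanishes wherever $a$ does by Lemma \ref{l:psi0}. So $\nu\leq Ca$ on $R$ for some constant $C$. By \eqref{eq:drop}, we have $a\leq A-\Psi A$. With \eqref{eq:recursion}, this gives
\[
\sum_{k\geq0}u(\psi_k)=\sum_{k\geq0}(\Psi^k\nu)(u)\leq C\sum_{k\geq0}(\Psi^kA-\Psi^{k+1}A)(u)\leq CA(u).\qedhere
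\]
\end{proof}

\begin{lemma}\label{l:nodecay}
Let $u\in N\cap\relint\rho_1$. If the $t_k$ are chosen close enough to $1$, then $\inf_{k\geq1}u(\psi_k)>0$.
\end{lemma}

\begin{proof}
Choose a small ball $\Omega$ around a general point of $S$ close to the base point. We may assume that each $q_\gamma$ maps $\Omega$ isomorphically onto an open subset of $O_{\rho_\gamma}$ lying above $X_0$, and that $q_\gamma^{-1}(O_{\rho_\gamma})=S$ near $\Omega$. Let $g$ be a continuous function on a concentric ball $\Omega'\subset\Omega$. Say that $\psi$ \emph{dominates $g$ at $\gamma$} if $g\circ q_\gamma^{-1}$ has a continuous extension $\hat g$ to a neighborhood of $q_\gamma(\Omega')$ in $U_{\rho_\gamma}$ such that $\psi-\hat g$ is psh. Thus $\psi_0$ dominates $\phi\circ q_1$ at $1$, and dominates $0$ at every other $\gamma$.

Suppose that $\psi_k$ dominates $g^{(\gamma)}$ at $\gamma$ for each $\gamma$. On a neighborhood in $Z$ of a slightly smaller ball, the function
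\[
\psi_{k+1}-\frac1d\sum_\gamma\hat g^{(\gamma)}\circ t_k\circ q_\gamma
\]
is psh. Given $\delta\in\Gamma$, shrink this neighborhood so that $q_\delta$ is finite onto its image, and average over the fibers of $q_\delta$. This preserves plurisubharmonicity and continuity, and it does not alter values on $S$. So $\psi_{k+1}$ dominates
\[
\frac1d\sum_\gamma g^{(\gamma)}\circ q_\gamma^{-1}\circ t_k\circ q_\gamma
\]
at every $\delta$. By choosing the $t_k$ successively close enough to $1$, we obtain a fixed ball $\Omega'$ on which every $\psi_k$ with $k\geq1$ dominates at $1$ a function as close as we please to $\frac1d\phi\circ q_1$, uniformly in $k$.

Let $x_0$ be the image under $q_1$ of the center of $\Omega'$. Choose $\epsilon>0$ and a compact neighborhood $L$ of $1$ in $T_c$ such that $\exp(\zeta e)tx_0\in q_1(\Omega')$ for $|\zeta|\leq\epsilon$ and $t\in L$. For a function $g$, put
\[
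G_g(x)=\frac1{2\pi}\int_0^{2\pi}g\bigl(\exp(\epsilon\mathrm{e}^{i\vartheta}e)\,x\bigr)\,d\vartheta-g(x).
\]
Then $G_g\geq0$ if $g$ is psh. Also $G_\phi>0$ on $Lx_0$, because $\langle m,e\rangle\neq0$. Pick $x$ in the open torus with $\exp(-Ru)x\to x_0$ as $R\to\infty$. By the previous paragraph, there is $c_0>0$, independent of $k\geq1$, such that
\[
G_{\psi_k}(t\exp(-Ru)x)\geq c_0\qquad\text{for $t\in L$ and $R$ large in terms of $k$.}
\]

Now define $\Phi_k(\eta)=\int_{T_c}\psi_k(t\exp(-\eta)x)\,dt$ for those $\eta\in N_\RR$ with $\exp(-\eta)x\in X_0$. This function is convex, and it is non-increasing in the directions of $\sigma$. The slope of $R\mapsto\Phi_k(Ru)$ tends to $-u(\psi_k)$. Integrating over $T_c$ gives
\[
\frac1{2\pi}\int_0^{2\pi}\Phi_k(Ru-\epsilon\cos\vartheta\cdot e)\,d\vartheta-\Phi_k(Ru)\geq c_0\operatorname{vol}(L).
\]
Since $u\in\relint\bar\rho_1$ and $e\in\RR\bar\rho_1$, we have $Cu\pm e\in\sigma$ for some $C>0$. By monotonicity, the left side is at most $\Phi_k((R-C\epsilon)u)-\Phi_k(Ru)$. Letting $R\to\infty$, we get $C\epsilon\,u(\psi_k)\geq c_0\operatorname{vol}(L)$.
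\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:steps}(\ref{step:zero})]
By Lemmas \ref{l:decay} and \ref{l:nodecay}, the function $a$ has a zero in some $\relint\rho_\gamma$. Its zero set is a finite union of rational cones, so it has a rational zero there.
\end{proof}

\section{Degenerating the cover:~proof of Theorem \ref{thm:steps}(\ref{step:sym})}

Our goal in this section is to turn zeros of $a$ into symmetries. Let $u\neq0$ be a rational zero of $a$. By Lemma \ref{l:defect}, its conjugates are monomial and take the same value on $J$. Call $u$ \emph{separated} if no exponent of $J$ attains this value for two distinct conjugates.

\begin{proposition}\label{p:degen}
If $u$ is separated, then there is a finite surjection $f'\colon X'\to Y$ from a toric germ with lattice $N$ such that $\ft_{f'}$ contains $\ft_f$ and a conjugate of $u$.
\end{proposition}

\begin{proof}
Let $u_1,\dots,u_l$ be the distinct conjugates of $u$, and let $v$ be their common restriction to $\cO_Y$. After scaling, they lie in $N$. Put
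\[
F_k=\{g\in\cO_X:\min_iu_i(g)\geq k\},\qquad\fa_k=F_k\cap\cO_Y,\qquad R=\bigoplus_{k\geq0}\fa_k/\fa_{k+1}.
\]

We first show that $R$ and $\cO_Y$ have the same completion. Let $J_i$ be the sum of the terms of $J$ of smallest $u_i$-weight. For $g\in\cO_Y$, put
\[
\xi(g)=\frac1{\deg f}\Tr_{X/Y}\Bigl(\sum_i\frac{J_i}{J}\,\partial_{u_i}g\Bigr).
\]
All exponents of $J_i\partial_{u_i}g$ are interior to $\sigma^\vee$. So $J_i\partial_{u_i}g\cdot\Theta$ is a holomorphic form on the smooth locus of $X$, and its trace $\Tr(J_i\partial_{u_i}g/J)\,\omega$ is a section of the canonical sheaf of $Y$. Hence $\xi$ is a derivation of $\cO_Y$.

Since $u$ is separated, $u_k(J_i/J)>0$ for $i\neq k$, while $u_k(J_k/J-1)>0$. Also $u_k(\partial_{u_i}g/g)\geq0$ and $u_k(\partial_{u_k}g/g-v(g))>0$. So $\sum_i(J_i/J)\partial_{u_i}g/g-v(g)$ has positive value under every extension of $v$. Taking the trace, we find
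\[
v\bigl(\xi(g)-v(g)g\bigr)>v(g).
\]
Thus $\xi$ acts on $\fa_k/\fa_{k+1}$ as multiplication by $k$. Its eigenspaces give compatible ring isomorphisms $\cO_Y/\fa_k\simeq R/R_{\geq k}$.

The ring $R'=\bigoplus F_k/F_{k+1}$ is generated over $\cO_X/F_1$ by finitely many monomials. It is integral over $R$, because the $i$th coefficient of the characteristic polynomial of an element of $F_k$ lies in $\fa_{ik}$. By the Artin--Tate lemma, $R$ is finitely generated over $\cO_Y/\fa_1$ and $R'$ is finite over $R$. Let $Y_0$ be the analytic germ defined by $R$ at its homogeneous maximal ideal. By the Artin--Rees lemma, $\fa_k$ lies in any given power of the maximal ideal for large $k$. The same holds for $R_{\geq k}$ by finite generation. So $Y_0$ and $Y$ are formally isomorphic, and hence isomorphic \cite{Art}.

The cones $C_i=\{m\in\sigma^\vee:\langle m,u_i\rangle\leq\langle m,u_k\rangle\text{ for all }k\}$ cover $\sigma^\vee$. Choose one of dimension $n$. The monomials outside $C_i$ span an ideal of $R'$, and the quotient defines the toric germ $X'$ with dual cone $C_i$. The map $f'\colon X'\to Y_0\simeq Y$ is finite, and surjective for dimension reasons. For $\lambda\in\ft_f$, the derivation $\partial_\lambda$ preserves $\cO_Y$ and the $F_k$, so $\lambda\in\ft_{f'}$. Finally, $\partial_{u_i}$ restricts to the Euler derivation of $R$, so $u_i\in\ft_{f'}$.
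\end{proof}

\begin{lemma}\label{l:select}
Suppose $a$ has a rational zero $u\neq0$ with $\partial_ub\notin\CC b$. Then there is a separated zero none of whose conjugates lies in $\ft_f$.
\end{lemma}

\begin{proof}
The set $K_0=\{x\in\sigma:a(x)=0,\ x(J)=1\}$ is a finite union of compact rational polytopes, and $x(b)=d$ on it. Scale $u$ so that $u\in K_0$. By hypothesis, $b$ has an exponent $m$ with $\langle m,u\rangle>d$. Put $h_1=\Nm\chi^m$. Since $\langle m,u^\gamma\rangle\geq u^\gamma(b)=d$ for all $\gamma$, we have $u(h_1)>d^2$. In contrast, \eqref{eq:eigen} gives $\lambda(h_1)=d\,\lambda(b)=d^2$ for $\lambda\in K_0\cap\ft_f$.

There are only countably many Newton polyhedra. So we can extend $h_1$ to a sequence $h_1,h_2,\ldots$ in $\cO_Y$ such that the functions $x\mapsto x(h_i)$ include all functions $x\mapsto x(g)$ with $0\neq g\in\cO_Y$. Let $K_i\subset K_{i-1}$ be the set on which $x(h_i)$ is maximal. Each $K_i$ is a nonempty finite union of compact rational polytopes, and each maximum is rational. Take $x\in\bigcap K_i$. The valuation $x$ has rational values on $\cO_Y$, hence on the finite extension $\cO_X$. So $x$ is rational. By Lemma \ref{l:defect}, its conjugates lie in $K_0$, and therefore in every $K_i$. As $x(h_1)>d^2$, none of them lies in $\ft_f$.

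Suppose that two distinct conjugates $x_1,x_2$ attain their value on $J$ at the same exponent. On the segment $[x_1,x_2]$, the value on $J$ is then identically $1$. So $a$ is convex on this segment. It is nonnegative and vanishes at both ends, so the segment lies in $K_0$. The functions $x\mapsto x(h_i)$ are concave, so by induction the segment lies in every $K_i$. All of its points then restrict to the same valuation of $\cO_Y$. This is impossible, since $f$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:steps}(\ref{step:sym})]
Suppose $u\notin\ft_f$ is a rational zero of $a$. If $\partial_ub\in\CC b$, then $u$ is its own only conjugate by Lemmas \ref{l:defect} and \ref{l:homog}, so it is separated. Otherwise we apply Lemma \ref{l:select}. In both cases we have a separated zero with no conjugate in $\ft_f$, and Proposition \ref{p:degen} contradicts the maximality of $\dim\ft_f$.
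\end{proof}

\section{The smoothness criterion:~proof of Theorem \ref{thm:smooth}}\label{sec:smooth}

Throughout this section, we suppose that $Y$ is singular and choose $f$ with $\dim\ft_f$ maximal. Theorem \ref{thm:steps} gives a chart $Z$, an exceptional component $S$, and an element $\lambda\in\ft_f$ in the relative interior of one of its cones. By \eqref{eq:eigen} and Lemmas \ref{l:homog} and \ref{l:cones}(\ref{cones:2}),
\[
\lambda\in\relint\rho_\gamma\qquad\text{for all }\gamma\in\Gamma.
\]
Let $V_\gamma\subset N_\RR$ be the span of $\rho_\gamma$. These spaces all have the same dimension. We first show that they define a single foliation on $\tX$.

\begin{lemma}\label{l:foliation}
Let $u\in V_\gamma$, and let $\xi$ be the lift of $\partial_u$ along $p_\gamma$. Then $\xi(\chi^m_\delta)=0$ for all $\delta\in\Gamma$ and $m\in V_\delta^\perp\cap M$.
\end{lemma}

\begin{proof}
Work at a general point of $S$. There $\chi^m_\delta$ is holomorphic and is killed by the lift of $\partial_\lambda$, which is the same along all sheets. So the coefficients of its characteristic polynomial with respect to $q_\gamma$ are germs on $U_{\rho_\gamma}$, at a point of $O_{\rho_\gamma}$, which are killed by $\partial_\lambda$. As $\lambda\in\relint\rho_\gamma$, these germs are pulled back under the projection $U_{\rho_\gamma}\to O_{\rho_\gamma}$. They are therefore killed by $\partial_u$, and so $\chi^m_\delta$ is killed by $\xi$. The identity theorem finishes the proof.
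\end{proof}

\begin{lemma}\label{l:equal}
The space $V_\gamma$ is independent of $\gamma$.
\end{lemma}

\begin{proof}
It suffices to show that $V_{\gamma\iota}=V_\gamma$ for an inertia element $\iota$, fixing a prime divisor $B$.

Suppose first that $\partial_u$ is tangent to $p_\gamma(B)$ for all $u\in V_\gamma$. The lift $\xi$ of $\partial_u$ along $p_\gamma$ is then holomorphic and tangent to $B$ at a general point of $B$. For $m\in V_{\gamma\iota}^\perp\cap M$, Lemma \ref{l:foliation} gives $\xi(\log\chi^m_{\gamma\iota})=0$, whereas $\xi(\log\chi^m_\gamma)=\langle m,u\rangle$. By Lemma \ref{l:inertia}, $\langle m,u\rangle=0$. So $V_\gamma\subset V_{\gamma\iota}$, and the two spaces are equal.

In the remaining case, $p_\gamma(B)$ meets the open torus, and its projection to $O_{\rho_\gamma}$ is generically a submersion. We claim that the strict transform of $B$ contains $S$.

Scale $\lambda$ so that it generates a circle action on $\tX$. The weights are nonnegative, so $\tX$ has an irreducible representative which is stable under the semigroup $\{0<|z|\leq1\}$. Using this representative, let $X'$ be the normalization of $U_{\rho_\gamma}$ along $p_\gamma$, and let $O'\subset X'$ be the preimage of $O_{\rho_\gamma}$. The semigroup acts on $X'$ and fixes $O'$ pointwise. The action extends holomorphically to $z=0$ on $\tX$ and on $U_{\rho_\gamma}$, hence on $X'$ by normality. At $z=0$ it is a retraction $X'\to O'$ covering the projection $U_{\rho_\gamma}\to O_{\rho_\gamma}$. In particular, $O'$ is irreducible.

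As $B$ is a component of $\{b=0\}$, its strict transform in $X'$ is stable under the action by \eqref{eq:eigen}. So it contains its image under the retraction. This image projects onto a subset of $O_{\rho_\gamma}$ with nonempty interior. Therefore the strict transform contains $O'$. By Definition \ref{def:chart}\ref{chart:a}, a dense open subset of $S$ lies in $O'$, which proves the claim.

By Definition \ref{def:chart}\ref{chart:b}, we now have $\tau_{\gamma\iota}=\tau_\gamma$, and $\iota$ acts on $Z$ fixing $S$ pointwise. Since $q_{\gamma\iota}=q_\gamma\circ\iota$, it follows that $\rho_{\gamma\iota}=\rho_\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $V$ be the common value of the $V_\gamma$. Since $\dim\bar\rho_1>\dim V$, some ray generator $v_i$ of $\bar\rho_1$ does not lie in $V$. As $Y$ is factorial, $f(D_i)$ is the zero set of a function $g\in\cO_Y$. This function vanishes on $S$, because $p$ maps the image of $S$ into $D_i$. Let $Z_1\subset Z$ be a component of $\{g=0\}$ containing $S$.

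The maps $U_{\tau_\gamma}\to U_\sigma$ contract no divisor, so neither does $Z\to\tX$. Hence $Z_1$ dominates a divisor of $\tX$ above $f(D_i)$, and some $p_\gamma$ maps this divisor onto $D_i$. Then $q_\gamma(Z_1)$ is the toric divisor of $v_i$ in $U_{\tau_\gamma}$. It contains $q_\gamma(S)$, so $v_i\in\rho_\gamma\subset V$. This is a contradiction.
\end{proof}

\section{Toric quotient singularities:~proof of Theorem \ref{thm:main}}

We use three facts about a toric germ $X$. The first two follow from the Cox presentation \cite{Cox}.
\begin{enumerate}[label=(\roman*)]
\item\label{fact:1} If the $v_i$ generate $N$, then $X$ has no nontrivial quasi-\'etale cover.
\item\label{fact:2} Every Weil divisor on $X$ is linearly equivalent to a toric one.
\item\label{fact:3} The invariants of any circle action on $\cO_X$ form the local ring of a toric germ.
\end{enumerate}
For \ref{fact:3}, recall that the automorphism group of an algebraic germ has a reductive subgroup containing a conjugate of every reductive subgroup \cite{HM}. The big torus is a maximal torus for dimension reasons. So the circle is conjugate to a subgroup of it, for which the statement is clear.

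\begin{proof}[Proof of Theorem \ref{thm:main}]
Normal germs of dimension at most one are smooth, so we may use Notation \ref{not:main}. Replace $N$ by the sublattice generated by the $v_i$. By \ref{fact:1}, the map $f$ then lifts to every quasi-\'etale cover of $Y$. So there is a quasi-\'etale cover $Y^+\to Y$ of maximal degree. It is Galois, and $Y^+$ has no nontrivial quasi-\'etale cover. We may thus assume $Y=Y^+$, and we must show that $Y$ is toric. We use induction on the number of rays of $\sigma$ minus $n$.

If $Y$ is factorial, it is smooth by Theorem \ref{thm:smooth}. Otherwise, let $L$ be a non-principal Weil divisor. Its class has infinite order, since a torsion class would give a quasi-\'etale cover. As $f_*f^*L=(\deg f)L$, the class of $f^*L$ has infinite order too. By \ref{fact:2}, we have $f^*L\sim\sum a_iD_i$. In particular, $\sigma$ is not simplicial. Consider the normal graded algebras
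\[
\bigoplus_{k\in\ZZ}\cO_Y(kL)\ \subset\ \bigoplus_{k\in\ZZ}\cO_X(kf^*L).
\]
The second is finitely generated over $\cO_X$. It is integral over the first, as one sees from characteristic polynomials. So the first is finitely generated as well. At the homogeneous maximal ideals, they define a finite surjection of normal germs $\widehat X\to\widehat Y$. Here $\widehat X$ is the toric germ of the cone in $N_\RR\oplus\RR$ spanned by the $(v_i,a_i)$. This cone has dimension $n+1$ and as many rays as $\sigma$. By induction, $\widehat Y$ has a toric quasi-\'etale cover $\widehat Y^+$.

The grading gives a circle action on $\widehat Y$ with invariant ring $\cO_Y$. A finite cover of this circle acts on $\widehat Y^+$. By \ref{fact:3}, its invariants define a toric germ $Y'$, which is finite over $Y$. The map $\widehat Y\to Y$ is a submersion over the smooth locus of $Y$. It sends no divisor into a subset of codimension two, because the same is true of $\widehat X\to X$. So $\widehat Y^+\to Y$ is a submersion in codimension one. Every prime divisor of $Y'$ is dominated by a prime divisor of $\widehat Y^+$, and it follows that $Y'\to Y$ is quasi-\'etale. Hence $Y=Y'$ is toric.
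\end{proof}

\end{document}
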